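\documentclass[english]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsfonts,amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\su}{\subseteq}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\bI}{\mathbf{I}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bh}{\mathbf{h}}

\title{Improving the constructions of Behrend and Rankin:\\ Sets without arithmetic progressions of any given length}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}\noindent
Let $r_k(N)$ be the largest size of a subset of $\{1,\dots,N\}$ with no $k$-term arithmetic progression. The constructions of Behrend and Rankin give $r_k(N)\ge N\cdot 2^{-(C+o(1))(\log_2 N)^{1/\lceil\log_2 k\rceil}}$, with a constant $C$ of order $\sqrt{k}\log k$. Elsholtz, Hunter, Proske and Sauermann showed that this constant is not optimal for $k=3$. We extend their theorem to every $k$, with a saving that grows with $k$: one can take $C=O((\log k)^{11})$. We also give explicit smaller constants for each $k\ge 3$.
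\end{abstract}

\section{Introduction}

For $k\ge3$, let $r_k(N)$ denote the largest size of a subset of $\{1,\dots,N\}$ that contains no non-constant arithmetic progression with $k$ terms. Szemer\'edi \cite{szemeredi} proved that $r_k(N)=o(N)$. For $k=3$, upper bounds of the shape $N\exp(-(\log N)^{c})$ were first obtained by Kelley and Meka \cite{kelley-meka} (see \cite{raghavan} for a better exponent), and quasipolynomial bounds for every $k$ have been announced in \cite{openai}.

The classical lower bounds are due to Behrend \cite{behrend} for $k=3$ and to Rankin \cite{rankin} in general. Write $\ell=\lceil \log k\rceil$, where all logarithms are to base $2$. In the form given by O'Bryant \cite{obryant}, these bounds say that for fixed $k$ and $N\to\infty$ we have
\begin{equation}\label{eq-shape}
r_k(N)\ge N\cdot 2^{-(C+o(1))(\log N)^{1/\ell}}
\end{equation}
with $C=R_k=\ell\cdot 2^{(\ell-1)/2}$. Note that $R_3=2\sqrt2$, and that $R_k$ has order $\sqrt k\log k$. The refinements of Elkin \cite{elkin} and Green--Wolf \cite{green-wolf} affect only the $o(1)$-term.

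Elsholtz, Hunter, Proske and Sauermann \cite{ehps} lowered the constant for $k=3$ to $2\sqrt{\log(24/7)}\approx2.667$, and Elsholtz and Roth \cite{elsholtz-roth} lowered it further to about $2.607$. Hunter \cite{hunter} remarked that such an improvement for three-term progressions reduces $R_k$ only by a factor close to $1$. He also announced more efficient building blocks for large $k$; we do not know the strength of the announced bounds.

Our main result extends the theorem of \cite{ehps} to all lengths and removes the power of $k$ from the constant altogether.

\begin{theorem}\label{thm-main}
There is an absolute constant $K$ such that (\ref{eq-shape}) holds for every $k\ge3$ with
\[C=K\cdot(\log k)^{11}.\]
\end{theorem}

This is smaller than $R_k$ by a factor $k^{1/2-o(1)}$, but it gives nothing for small $k$. The next theorem shows that $R_k$ is not optimal for any $k$, and it improves the bounds of \cite{ehps,elsholtz-roth}.

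\begin{theorem}\label{thm-explicit}
For $k\in\{3,4\}$, the bound (\ref{eq-shape}) holds with $C=2\sqrt{2\log(1/0.579)}<2.512$. For every $k\ge5$, it holds with $C=(\log\frac32)^{1/\ell}R_k$. In particular, for $5\le k\le 8$ the constant $R_k=6$ can be replaced by $5.02$.
\end{theorem}

As in \cite{ehps}, the case $k=3$ has a counterpart over finite fields. Let $r_3(G)$ be the largest size of a subset of the abelian group $G$ without distinct $x,y,z$ satisfying $x+z=2y$. The bound $r_3(\mathbb F_p^n)\ge(cp)^n$ for large $n$ was proved with $c=0.54$ in \cite{ehps} and with $c=0.5549$ in \cite{elsholtz-roth}. By Ellenberg and Gijswijt \cite{ellenberg-gijswijt}, it fails for $c=0.85$ and large $p$.

\begin{theorem}\label{thm-fields}
Let $m\ge3$ be odd and let $0<c<0.579$. Then $r_3(\Z_m^n)\ge(cm)^n$ for all $n$ that are sufficiently large in terms of $m$ and $c$.
\end{theorem}

We do not improve the exponent $1/\ell$ in (\ref{eq-shape}), and we do not know whether it can be improved. We have not optimized the power $11$ in Theorem \ref{thm-main}. The main new ingredient is an estimate for the number of polynomial sequences modulo $1$ with prescribed coincidences among their values (Proposition \ref{prop-count}).

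Section \ref{sect-overview} explains the approach and states the key propositions. The theorems are derived in Section \ref{sect-deduction}, the building blocks are constructed in Section \ref{sect-blocks}, and the counting estimate is proved in Section \ref{sect-count}.

\textit{Notation.} We write $[k]=\{0,\dots,k-1\}$ and $\T=\R/\Z$, and $\mu$ is the Haar probability measure. For $x\in\T^b$, let $\|x\|$ be the largest distance of a coordinate of $x$ from $0$. The Euclidean norm on $\R^b$ is $|\cdot|$, and $\Delta x_j=x_{j+1}-x_j$. Implied constants are absolute unless a subscript indicates otherwise.

\section{Proof Overview}
\label{sect-overview}

A sequence $x_0,\dots,x_{k-1}$ in an abelian group is a \emph{$(k,D)$-progression} if $\Delta^{D+1}x_j=0$ wherever this is defined. Terms may repeat. So $(k,1)$-progressions are arithmetic progressions. A $(k,D)$-progression in $\T$ is the reduction of a real polynomial of degree at most $D$, and it is determined by any $D+1$ consecutive terms.

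Along a progression of degree $D$ in $\R^d$, the squared norm is a progression of degree $2D$. Rankin's construction uses this observation $\ell-1$ times, with $D=1,2,4,\dots,2^{\ell-2}$. At each stage one maps the integers into a torus and restricts to a subset on which progressions can be lifted to $\R^d$. The classical choice of this subset is a cube of side $2^{-D}$, for the following reason.

\begin{fact}\label{fact-lift}
Suppose that the terms of a finite real sequence lie in a half-open interval of length $2^{-D}$, and that its differences of order $D+1$ are integers. Then the sequence is a real polynomial of degree at most $D$.
\end{fact}

Indeed, the coefficients of $\Delta^{D+1}$ sum to $0$ and the positive ones sum to $2^D$, so these integers have absolute value less than $1$. The cube costs $D$ bits of density per dimension. We replace it by the following kind of building block.

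\begin{definition}
A measurable set $B\su\T^b$ is \emph{$\eps$-rigid for $(k,D)$}, with \emph{multiplier} $q\in\{1,2,\dots\}$, if every $(k,D)$-progression in $B$ satisfies $\|q(x_i-x_j)\|\le\eps$ for all $i,j\in[k]$. A number $a>0$ is \emph{$(k,D)$-admissible} if for every $\eps>0$ there are $b\ge1$ and an $\eps$-rigid set $B\su\T^b$ with $\mu(B)\ge2^{-(a+\eps)b}$.
\end{definition}

The multiplier allows progressions close to torsion points, which do no harm in the integers. The next proposition is the Rankin--O'Bryant argument, run with arbitrary blocks.

\begin{proposition}\label{prop-transfer}
If $a_i$ is $(k,2^{i-1})$-admissible for $i=1,\dots,\ell-1$, then (\ref{eq-shape}) holds with
\[C=\ell\cdot\Big(\prod_{i=1}^{\ell-1}2a_i\Big)^{1/\ell}.\]
\end{proposition}

\begin{proposition}\label{prop-explicit}
The following statements hold.
\begin{itemize}
\item[(i)] If $1\le D<k/2$, then $D$ is $(k,D)$-admissible.
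\item[(ii)] If $k\ge5$, then $\log\frac32$ is $(k,1)$-admissible.
\item[(iii)] If $k\ge3$, then $\log(1/0.579)$ is $(k,1)$-admissible, with powers of $2$ as multipliers.
\end{itemize}
\end{proposition}

Part (i) recovers the constant $R_k$. Since $C$ is a geometric mean, a saving at boundedly many stages has little effect for large $k$. Theorem \ref{thm-main} comes from a saving at almost all stages.

\begin{proposition}\label{prop-main}
There is an absolute constant $K_0\ge1$ such that $K_0\ell^{10}D^2/k$ is $(k,D)$-admissible whenever $1\le D<k/2$.
\end{proposition}

To prove this, we cut $\T^b$ into tiny boxes, keep a random collection of them, and put a thin spherical shell into each. Randomly placed small shells were also used by Green \cite{green} and Hunter \cite{hunter-vdw} to bound van der Waerden numbers. The shells will take care of progressions that visit at most about $k/D$ boxes. Progressions that visit more boxes must be destroyed by the random choice. If each box is kept with probability $2^{-ab}$, then $V$ given boxes survive with probability $2^{-abV}$. So in each coordinate there should be at most $2^{aV}$ ways of visiting $V$ boxes. A count that ignores the coincidences gives at least $2^{D^2}$ ways, which loses a factor $D$ in $a$ when $V\approx k/D$. The following estimate avoids this loss.

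For an interval $I\su[k]$, let $I^-$ be the interval obtained by deleting $\lfloor k/(8\ell)\rfloor$ elements at each end.

\begin{proposition}\label{prop-count}
Let $1\le D\le k/(30\ell^2)$ and $M=k^{12D}$, and cut $\T$ into the arcs $[r/M,(r+1)/M)$. Fix an interval $I\su[k]$ with $|I|\ge k/2$ and a partition of $I$ into $V$ classes. Call a $(k,D)$-progression $f$ in $\T$ \emph{compatible} if $\|f_i-f_j\|\le1/M$ whenever $i$ and $j$ are in the same class. Its \emph{itinerary} is the list of the arcs containing $f_j$ for $j\in I^-$. Then the number of itineraries of compatible progressions is at most
\[2^{O(\ell^4(D+D^2V/k))}.\]
\end{proposition}

\section{Deduction of main results}
\label{sect-deduction}

Fix $k$. Let $\rho_D(N)$ be the largest density of a subset of $\{1,\dots,N\}$ with no non-constant $(k,D)$-progression. Then $r_k(N)=N\rho_1(N)$, and always $\rho_D(N)\ge1/N$. The following step is modelled on \cite{green-wolf,obryant}.

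\begin{lemma}\label{lem-step}
Let $1\le D<k/2$, let $a$ be $(k,D)$-admissible and let $\eps>0$. There is $b\ge1$ such that for every $N$ and every positive multiple $d$ of $b$ we have
\[\rho_D(N)\ge 4^{-D-1}\cdot2^{-(a+\eps)d}\cdot\rho_{2D}(N'),\qquad\text{where }N'=\lceil4^{D+2}dN^{2/d}\rceil.\]
\end{lemma}

\begin{proof}
Choose $0<\eta<2^{-D}$ with $2^{-\eta}(1-2\eta)\ge2^{-\eps}$. Let $B\su\T^b$ be $\eta$-rigid with multiplier $q$ and $\mu(B)\ge2^{-(a+\eta)b}$. For $x\in\T^d$, let $\phi(x)\in[0,1)^d$ represent $qx$. By averaging, some translate of $B^{d/b}$ meets $\phi^{-1}([\eta,1-\eta)^d)$ in a set $S$ with $\mu(S)\ge2^{-(a+\eps)d}$. Along a $(k,D)$-progression in $S$, each coordinate of $\phi$ varies by at most $\eta$. So by Fact \ref{fact-lift}, for every $D'\le D$ the map $\phi$ takes $(k,D')$-progressions in $S$ to real polynomials of degree at most $D'$.

Put $\delta=2^{-D-2}N^{-1/d}$. Since $2^DN(2\delta)^d<1$, a union bound gives $\theta\in\T^d$ with $\|qu\theta\|>\delta$ for all integers $1\le u\le2^DN$. Let $E\su\{1,\dots,N'\}$ attain $\rho_{2D}(N')$. For independent uniformly random $\alpha\in\T^d$ and $\beta\in[-N',N'+1]$, let $A$ be the set of $x\in\{1,\dots,N\}$ with
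\[\alpha+x\theta\in S\qquad\text{and}\qquad\beta+\delta^{-2}|\phi(\alpha+x\theta)|^2\in E+[0,4^{-D}).\]
As $0\le\delta^{-2}|\phi|^2\le N'$, the expected density of $A$ is $\mu(S)\cdot4^{-D}|E|/(2N'+1)$. This is at least the claimed bound.

Suppose that $A$ contains a non-constant $(k,D)$-progression $(x_j)$, of exact degree $D'\ge1$. Then $u=\Delta^{D'}x_0$ satisfies $1\le|u|\le2^DN$. The sequence $P_j=\phi(\alpha+x_j\theta)$ is a polynomial of degree at most $D'$. The vector $v=\Delta^{D'}P_0$ represents $qu\theta$, so $|v|>\delta$. Therefore $t_j=\beta+\delta^{-2}|P_j|^2$ is a polynomial of degree $2D'<k$ with
\[\Delta^{2D'}t_0=\binom{2D'}{D'}\delta^{-2}|v|^2>1.\]
Write $t_j=e_j+r_j$ with $e_j\in E$ and $r_j\in[0,4^{-D})$. By Fact \ref{fact-lift}, the sequence $(r_j)$ is a polynomial of degree at most $2D$. Hence so is $(e_j)$, which must then be constant. This gives $|\Delta^{2D'}t_0|=|\Delta^{2D'}r_0|<1$, a contradiction.
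\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-transfer}]
Fix $\eps>0$ and put $T=(\log N\cdot\prod_i2a_i)^{1/\ell}$. Starting with $N_1=N$, apply Lemma \ref{lem-step} to $N_i$ with $D=2^{i-1}$ and $d=d_i=T/a_i+O_{k,\eps}(1)$, and let $N_{i+1}=N_i'$. Then
\[\log N_{i+1}=(2/d_i)\log N_i+O_{k,\eps}(\log\log N)\qquad(1\le i\le \ell-1).\]
It follows that $\log N_\ell=(1+o(1))\log N\cdot\prod_i(2a_i/T)=(1+o(1))T$. Using $\rho_{2^{\ell-1}}(N_\ell)\ge1/N_\ell$, we obtain
\[\log\frac1{\rho_1(N)}\le\Big(\ell+\eps\sum_i\frac1{a_i}+o(1)\Big)T.\]
Since $\eps$ was arbitrary, this proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
We have $k>2^{\ell-1}$, so Proposition \ref{prop-main} allows us to take $a_i=K_0\ell^{10}4^{i-1}/k$ for $i\le\ell-1$. Since $\prod_i4^{i-1}=2^{(\ell-1)(\ell-2)}\le(k/2)^{\ell-1}$, we get $\prod_i2a_i\le(K_0\ell^{10})^{\ell-1}$. Thus Proposition \ref{prop-transfer} gives $C\le K_0\ell^{11}$.
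\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-explicit}]
In Proposition \ref{prop-transfer}, take $a_1$ from part (iii) of Proposition \ref{prop-explicit} if $k\le4$, and from part (ii) if $k\ge5$. For $i\ge2$, take $a_i=2^{i-1}$ from part (i).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-fields}]
Choose $0<\eps<1/m$ with $c'=0.579\cdot2^{-\eps}>c$. By Proposition \ref{prop-explicit}(iii), there is a set $B\su\T^b$ of measure at least $(c')^b$ that is $\eps$-rigid for $(3,1)$, with a multiplier $q$ coprime to $m$. Let $d=b\lfloor n/b\rfloor$. Some translate of $B^{d/b}$ contains at least $(c'm)^d$ points of the subgroup $(\frac1m\Z/\Z)^d\cong\Z_m^d$. If three of them satisfy $x+z=2y$, then $\|q(x-y)\|<1/m$, and so $x=y$. Hence $r_3(\Z_m^n)\ge(c'm)^d\ge(cm)^n$ for large $n$.
\end{proof}

\section{Construction of the building blocks}
\label{sect-blocks}

We first prove Proposition \ref{prop-explicit}(i) and Proposition \ref{prop-main}, assuming Proposition \ref{prop-count}. Both proofs use the following property of thin shells.

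\begin{lemma}\label{lem-shell}
Let $P:\R\to\R^b$ be a polynomial of degree at most $D$. Suppose that $|P(j)|^2\in[\rho,\rho+b^{-2D}]$ for $2D+1$ elements $j\in[k]$, where $0\le\rho\le b$. Then $|P(i)-P(j)|=O_k(b^{-1/2})$ for all $i,j\in[k]$.
\end{lemma}

\begin{proof}
By Lagrange interpolation, the polynomial $|P|^2-\rho$ is $O_k(1)$ on the real interval $[0,b]$. So $|P(bt)|=O_k(b^{1/2})$ for $t\in[0,1]$. Hence the coefficient of $t^r$ in $P(t)$ has norm $O_k(b^{1/2-r})$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-explicit}(i)]
By Fact \ref{fact-lift}, every $(k,D)$-progression in the cube $[0,2^{-D})^b$ is a real polynomial. Some shell $|x|^2\in[\rho,\rho+b^{-2D}]$ contains a proportion at least $b^{-2D-1}$ of the cube. For large $b$, this part of the cube is $\eps$-rigid by Lemma \ref{lem-shell}, and its measure is at least $2^{-(D+\eps)b}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-main}]
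We choose large absolute integers $K_1,K_2,K_0$, in this order, and put $a=K_0\ell^{10}D^2/k$. By Proposition \ref{prop-explicit}(i) we may assume that $a<D$. Define
\[M=k^{12D},\qquad Q=2^{K_1\ell^4D},\qquad D^*=K_2\ell^3D,\qquad M^*=k^{12D^*}.\]
Then $M^*\ge QM$, and $a<D$ implies $D^*\le k/(30\ell^2)$. Let $b$ be large, and cut $\T^b$ into boxes of side $1/M^*$.

Put $I^{(0)}=[k]$ and $I^{(s+1)}=(I^{(s)})^-$ for $0\le s<\ell$. All these intervals have at least $3k/4$ elements. For a $(k,D)$-progression $x$ in $\T^b$, let $V_s$ be the number of boxes that contain a term $x_j$ with $j\in I^{(s)}$. Since $V_0\le2^\ell$ and $V_\ell\ge1$, we can fix $s=s(x)<\ell$ with $V_s\le2V_{s+1}$. We partition $I^{(s)}$ into $V_s$ classes, according to the box containing $x_j$. If $V_{s+1}\ge k/(4D)$, we call the set of the $V_{s+1}$ boxes visited on $I^{(s+1)}$ \emph{forbidden}.

Let us count the forbidden sets of a given size $v\ge k/(4D)$. There are at most $\ell k^k$ choices for $s$ and the partition. The partition is the same for all $b$ coordinates, and each coordinate of $x$ is a compatible $(k,D^*)$-progression. By Proposition \ref{prop-count}, applied with $D^*$, the logarithm of the number of itineraries in one coordinate is
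\[O\big(\ell^4(D^*+(D^*)^2v/k)\big)=O(K_2^2\ell^{10}D^2v/k)\le av/2.\]
So there are at most $\ell k^k2^{abv/2}$ forbidden sets of size $v$.

Keep each box independently with probability $2^{-ab}$. For large $b$, the expected number of forbidden sets that are kept entirely is less than $1$. Delete one box from each of them. As $2^{-a}M^*>1$, some outcome leaves a union of boxes $B_0$ that contains no forbidden set and has $\mu(B_0)\ge2^{-ab-1}$. For $y\in\T^b$, let $\bar y\in[0,1/M^*)^b$ be the position of $y$ relative to the corner of its box. For some $\rho\in[0,b]$, the set
\[B=\{y\in B_0:|\bar y|^2\in[\rho,\rho+b^{-2D}]\}\]
has measure at least $b^{-2D-1}2^{-ab-1}\ge2^{-(a+\eps)b}$.

It remains to show that $B$ is $\eps$-rigid. Let $x$ be a $(k,D)$-progression in $B$, and let $s=s(x)$. Then $V_{s+1}<k/(4D)$ and $V_s<k/(2D)$. In particular, there is a set $J\su I^{(s+1)}$ within one class with $|J|\ge3D\ge2D+1$.

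Let $f$ be one coordinate of $x$. Since $Q/M^*\le1/M$, the multiples $0,f,2f,\dots,Qf$ are all compatible in the sense of Proposition \ref{prop-count}, now applied with $D$. As $V_s<k/(2D)$, there are at most $Q$ itineraries, so two of these multiples have the same one. Thus there is $1\le e\le Q$ with $\|ef_j\|\le1/M$ for all $j\in I^{(s+1)}$. By Fact \ref{fact-lift}, there is a real polynomial $P$ of degree at most $D$ such that $|P(j)|\le1/(eM)$ and $eP(j)\equiv ef_j\pmod 1$ on $I^{(s+1)}$.

The sequence $\tau_j=f_j-P(j)$ is a $(k,D)$-progression in $\T$, and $e\tau$ vanishes on $I^{(s+1)}$, hence on all of $[k]$. For $i,j\in J$ we have
\[\|\tau_i-\tau_j\|\le\frac1{M^*}+\frac2{eM}<\frac1e,\]
so $\tau$ is constant on $J$. Therefore, in this coordinate, $\bar x_i-\bar x_j$ is congruent to $P(i)-P(j)$ for $i,j\in J$. Both numbers have absolute value less than $1/2$, so they are equal.

Collect the polynomials $P$ of the $b$ coordinates into one polynomial $\mathbf P:\R\to\R^b$. After adding a constant vector, it satisfies $\mathbf P(j)=\bar x_j$ for $j\in J$. With $q=Q!$, Lemma \ref{lem-shell} now gives
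\[\|q(x_i-x_j)\|\le q\,|\mathbf P(i)-\mathbf P(j)|=O_k(b^{-1/2})\]
for all $i,j\in[k]$. This is at most $\eps$ for large $b$.
\end{proof}

We turn to the two explicit blocks of degree $1$. They are obtained by slicing a product set along a potential, as in \cite{ehps}.

\begin{lemma}\label{lem-potential}
Let $T\su\T^d$ and $F:T\to\R$ be measurable, with $F$ bounded, and let $q,e$ be positive integers with $2e<k$. Suppose that every $(k,1)$-progression in $T$ satisfies
\[F(x_0)+F(x_{2e})-2F(x_e)\ge\|q(x_1-x_0)\|^2.\]
Then for every $\eps>0$ and all large $m$, some subset of $T^m$ of measure at least $2^{-\eps m}\mu(T)^m$ is $\eps$-rigid for $(k,1)$ with multiplier $q$.
\end{lemma}

\begin{proof}
Restrict the sum of $F$ over the $m$ factors to the most popular interval of length $\eps^2/(2k^2)$. This loses a factor linear in $m$. For a progression in the resulting set, summing the hypothesis over the factors gives $\|q(x_1-x_0)\|\le\eps/k$.
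\end{proof}

The interval in the next proof was used in $\Z_m^n$ by Elsholtz, Klahn and Lipnik \cite{ekl}.

\begin{proof}[Proof of Proposition \ref{prop-explicit}(ii)]
Let $x_0,\dots,x_4\in T=[0,2/3)$ be a progression modulo $1$ with difference $u$. We have $\|u\|\le1/3$ or $\|2u\|\le1/3$. A step of length at most $1/3$ cannot jump over $[2/3,1)$, so in both cases $x_0+x_4=2x_2$ holds in $\R$. Hence $x_0^2+x_4^2-2x_2^2=2(x_2-x_0)^2\ge\|2u\|^2$. Now apply Lemma \ref{lem-potential} with $q=e=2$.
\end{proof}

For part (iii) we add one coordinate at a time. The outline of the step, with one half of the new levels carrying ordinary slices and one quarter carrying doubled slices, comes from \cite{ehps} and from the tower in \cite{elsholtz-roth}. We take preimages under doubling in all old coordinates at once, which the multiplier permits, and we carry a condition on sums of three points through the induction.

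Put $\beta=0.114$ and $c=\frac34-\frac32\beta=0.579$. Let $\theta(s)=\frac3{10}+\frac65s$. Note that
\begin{equation}\label{eq-theta}
s_1+s_2+s_3=\tfrac12\quad\text{implies}\quad\theta(s_1)+\theta(s_2)+\theta(s_3)=\tfrac32.
\end{equation}
Define $v(t)=c$ for $t\ge\frac34$, and
\[v(t)=t-\beta-\tfrac\beta2u(t)^2,\qquad u(t)=\tfrac{16}3\max\{0,t-\tfrac9{16}\},\qquad\text{for }\tfrac3{10}\le t\le\tfrac34.\]
The function $v$ is continuous, concave and non-decreasing, and $v>1/6$.

\begin{fact}\label{fact-v}
For $\frac3{10}\le t\le\frac34$ we have $\int_0^tv\big(\theta(\min\{s,\frac32-2s\})\big)\,ds\ge c\,v(t)$.
\end{fact}

\begin{proof}
The function $g(y)=c-v(\frac34-y)$ on $[0,0.45]$ is convex and non-negative, with $g(0)=0$. Its integral is
\[G=\tfrac12\cdot0.45^2-\tfrac\beta2\big(0.45-\tfrac1{16}\big)=0.0791625<0.0792072=\tfrac65\beta c.\]
The integrand in the statement equals $c-g(0.45-\frac65s)$ for $s\le\frac38$, equals $c$ for $\frac38\le s\le\frac9{16}$, and equals $c-g(0.45u(s))$ for $s\ge\frac9{16}$. With $u=u(t)\in[0,1]$, convexity gives $g(uy)\le ug(y)$. So the integral is at least
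\[ct-\tfrac56G-\tfrac5{12}\int_0^{0.45u}g(y)\,dy\ \ge\ ct-\tfrac56G-\tfrac5{12}u^2G\ \ge\ c\,v(t).\qedhere\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-explicit}(iii)]
Fix $0<\gamma<1/6$. Let $s_x\in[0,1)$ denote the first coordinate of a point $x$. For every $d\ge1$ we construct a measurable set $T_d\su\T^d$ with first coordinates below $\frac34$, a point $w_d\in\T^d$ and a bounded measurable function $F_d$ on $T_d$, with the following properties.
\begin{itemize}
\item[(a)] If $x,y,z\in T_d$ and $x+y+z=w_d$, then $s_x+s_y+s_z\ge\frac32$.
\item[(b)] If $x,y,z\in T_d$ and $x+z=2y$, then $F_d(x)+F_d(z)-2F_d(y)\ge\|2^d(x-y)\|^2$.
\item[(c)] For $t\ge\frac3{10}$ we have $\mu(\{x\in T_d:s_x<t\})\ge\frac14(c(1-6\gamma))^{d-1}v(t)$.
\end{itemize}
The result then follows from Lemma \ref{lem-potential} with $q=2^d$ and $e=1$, by taking $\gamma$ small and $d$ large.

For $d=1$, take $T_1=[\frac14,\frac34)$, $w_1=\frac12$ and $F_1(x)=2s_x^2$. For the step, write $x=(s_x,x')\in\T\times\T^d$. Call $x$ \emph{low} if $0<s_x<\frac12-\gamma$, and \emph{high} if $\frac12<s_x<\frac34$. Put $\hat x=x'$ for low $x$ and $\hat x=w_d-2x'$ for high $x$. Let $T_{d+1}$ consist of the low and high points $x$ with
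\[\hat x\in T_d\qquad\text{and}\qquad s_{\hat x}<\theta\big(\min\{s_x,\tfrac32-2s_x\}\big).\]
Put $w_{d+1}=(\frac12,w_d)$ and $F_{d+1}(x)=\Lambda s_x^2+4F_d(\hat x)$, where $\Lambda$ is large.

If (a) fails, then $s_x+s_y+s_z=\frac12$. So all three points are low, and by (\ref{eq-theta}) the points $\hat x,\hat y,\hat z$ violate (a) for $T_d$.

For (b), consider the integer $r=s_x+s_z-2s_y\in\{-1,0,1\}$. If $r=-1$, then $y$ is high, $x$ and $z$ are low, and $s_x+s_z+(\frac32-2s_y)=\frac12$. Since $\hat x+\hat y+\hat z=w_d$, this again contradicts (\ref{eq-theta}) and (a) for $T_d$. If $r=1$, or if $r=0$ and exactly one of $x,z$ is low, then $s_x^2+s_z^2-2s_y^2\ge\gamma^2/2$. In these cases (b) holds for large $\Lambda$, as $F_d$ is bounded. In the remaining case, $r=0$ and the three points are all low or all high. Then $\hat x+\hat z=2\hat y$, and the left-hand side of (b) is at least
\[2\Lambda(s_x-s_y)^2+4\|2^d(\hat x-\hat y)\|^2\ge\|2^{d+1}(x-y)\|^2.\]

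Finally, the map $x'\mapsto w_d-2x'$ preserves Haar measure. So (c) follows by integrating over $s_x$ and using Fact \ref{fact-v}. Omitting the levels in $[\frac12-\gamma,\frac12]$ decreases the integral there by at most $\gamma c\le6\gamma c\,v(t)$.
\end{proof}

\section{Counting progressions with prescribed coincidences}
\label{sect-count}

In this section we prove Proposition \ref{prop-count}. We reveal the values of a progression one class at a time. For a compatible progression, a class is only about as informative as a single one of its points. For an unrestricted progression of slightly larger degree, a class with $E$ uncertain points is about $E$ times as informative. Comparing the two will give the bound.

We use mutual information $\bI$, Shannon entropy $\bH$ and differential entropy $\bh$, with their standard properties \cite{cover-thomas}. In particular, we use the \emph{Gaussian channel bound}: if a real random variable of absolute value at most $\tau$ is observed with independent additive noise $N(0,\sigma^2)$, then the observation carries at most $\frac12\log(1+\tau^2/\sigma^2)$ bits of information about it. These bounds add over observations with independent noise, and reducing modulo $1$ cannot increase the information.

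Let $\PP_D$ be the compact group of $(k,D)$-progressions in $\T$. For a random $f\in\PP_D$ and a negative integer power $\sigma$ of $k$, put
\[Y_j=f_j+Z_j\pmod 1\qquad(j\in[k]),\]
where the $Z_j$ are $N(0,\sigma^2)$ variables, independent of each other and of $f$. For $A,J\su[k]$, define
\[\Phi_{f,\sigma}(A\mid J)=\bI(f;Y_A\mid Y_J).\]
Elements of $A\cap J$ can be dropped from $A$. For disjoint $A$ and $J$ we have
\begin{equation}\label{eq-diff}
\Phi_{f,\sigma}(A\mid J)=\bh(Y_A\mid Y_J)-\bh(Z_A\bmod1).
\end{equation}
So $\Phi=\Phi_{f,\sigma}$ is non-negative, increasing and subadditive in $A$, and decreasing in $J$. It obeys the chain rule $\Phi(A\cup A'\mid J)=\Phi(A\mid J)+\Phi(A'\mid J\cup A)$. When $f$ is uniformly distributed on $\PP_D$, we write $\Psi_{D,\sigma}$ for $\Phi_{f,\sigma}$. For $y\in\T$, let $[y]_\sigma$ be the arc $[r\sigma,(r+1)\sigma)$ containing $y$.

\begin{lemma}\label{lem-basic}
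For every random $f\in\PP_D$, the following statements hold.
\begin{itemize}
\item[(i)] $\Phi_{f,\sigma}(A\mid J)\le\Psi_{D,\sigma}(A\mid J)$.
\item[(ii)] If $j\notin J$, then $\Phi_{f,\sigma}(j\mid J)=\bH([f_j]_\sigma\mid Y_J)+O(1)$. In particular, this is at most $\log(1/\sigma)+O(1)$.
\end{itemize}
\end{lemma}

\begin{proof}
For (i), let $g$ be uniform on $\PP_D$ and independent of everything else. Then $f+g$ is uniform. In (\ref{eq-diff}) for $f+g$, conditioning on $g$ can only decrease the first term, and it turns this term into the one for $f$.

For (ii), put $\xi=[f_j]_\sigma$. Then
\[\Phi_{f,\sigma}(j\mid J)=\bH(\xi\mid Y_J)-\bH(\xi\mid Y_j,Y_J)+\bI(f;Y_j\mid\xi,Y_J).\]
The second term is $O(1)$, because $\xi$ and $[Y_j]_\sigma$ are at most $|Z_j|/\sigma+1$ arcs apart. The third term is $O(1)$ by the Gaussian channel bound.
\end{proof}

The next lemma says that raising the degree by $E$ nearly cancels the effect of $E$ observations.

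\begin{lemma}\label{lem-raise}
Let $E\ge1$ and $k^E\sigma<1$. If $F\su[k]$ has at most $E$ elements and $j\notin F$, then
\[\Psi_{D+E,\,k^E\sigma}(j\mid J\cup F)\ge\Psi_{D,\sigma}(j\mid J)-O(E\ell).\]
\end{lemma}

\begin{proof}
We may assume $j\notin J$. Let $f$ be uniform on $\PP_D$. Put $n_i=\prod_{r\in F}(i-r)$ and $g_i=n_if_i$. Then $g\in\PP_{D+E}$ vanishes on $F$, and $|n_i|\le k^E$ for $i\in[k]$. Observations $Y'_{J\cup F}$ of $g$ with noise level $k^E\sigma$ can be produced from $Y_J$ and independent randomness: for $i\in J$ add Gaussian noise of variance $(k^{2E}-n_i^2)\sigma^2$ to $n_iY_i$, and for $i\in F\setminus J$ output pure noise. Since $n_j\ne0$, the arc $[g_j]_{k^E\sigma}$ leaves at most $k^E+2|n_j|\le3k^E$ possibilities for $[f_j]_\sigma$. Hence
\[\bH([g_j]_{k^E\sigma}\mid Y'_{J\cup F})\ge\bH([g_j]_{k^E\sigma}\mid Y_J)\ge\bH([f_j]_\sigma\mid Y_J)-\log(3k^E).\]
Now apply both parts of Lemma \ref{lem-basic}.
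\end{proof}

We also need to bound the uncertainty on a whole interval by the uncertainty at a typical point.

\begin{lemma}\label{lem-sample}
Let $D,u\ge1$ be integers and let $\sigma\le k^{-D-5}$. Suppose that the interval $I\su[k]$ is obtained by extending the interval $I'$ by at least $Du$ elements at each end. Then $\Psi=\Psi_{D,\sigma}$ satisfies, for every $J\su[k]$,
\[\Psi(I'\mid J)\le\frac2u\sum_{j\in I}\Psi(j\mid J)+O\Big(\frac{k\ell}u\Big).\]
\end{lemma}

\begin{proof}
The interval $I$ contains $u$ disjoint sets of $D+1$ consecutive integers, and it splits into $u$ residue classes modulo $u$. Choose such a set $W$ and such a class $U$, each carrying at most a fraction $1/u$ of the sum over $I$. With $R=W\cup U$ and $A=I'\setminus R$ we have
\[\Psi(I'\mid J)\le\sum_{j\in R}\Psi(j\mid J)+\Psi(A\mid R).\]
So it suffices to show that $\Psi(A\mid R)=O(|U|\ell)$.

Let $P$ be the real polynomial of degree at most $D$ with $P(i)=Z_i$ for $i\in W$, and put $X_j=Z_j-P(j)$. The progression $f+P$ is uniform on $\PP_D$ and independent of $Z$. Knowing it is equivalent to knowing $Y_W$. As $Y_j=(f+P)_j+X_j$ modulo $1$, equation (\ref{eq-diff}) becomes
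\[\Psi(A\mid R)=\bh(X_A\bmod1\mid X_U\bmod1)-\bh(Z_A\bmod1).\]
Each $X_j$ and each $Z_j$ is a centred Gaussian with standard deviation at most $(D+2)k^D\sigma\le k^{-3}$. So the vectors of nearest integers to $X_U$ and to $Z_A$ have entropy $O(1)$. Reduction modulo $1$ does not increase differential entropy, and therefore
\[\Psi(A\mid R)\le\bh(X_A\mid X_U)-\bh(Z_A)+O(1).\]

For $j\in A$, interpolate at the $D$ nearest elements of $U$ on each side of $j$. This gives $P(j)=\sum_{i\in U}\lambda_{ji}P(i)$, with Lagrange coefficients $|\lambda_{ji}|\le D!^2/(D!\,(D-1)!)=D$. Thus $X_A-\lambda X_U=Z_A-\lambda Z_U$, and
\[\bh(X_A\mid X_U)-\bh(Z_A)\le\bh(Z_A-\lambda Z_U)-\bh(Z_A)=\tfrac12\log\det(\mathrm{Id}+\lambda\lambda^{\mathsf T}).\]
The matrix $\lambda\lambda^{\mathsf T}$ has rank at most $|U|$ and eigenvalues at most $k^4$, so this is $O(|U|\ell)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-count}]
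Choose one compatible progression for each itinerary, and let $f$ be uniformly distributed on these representatives. Put
\[\sigma=k/M,\qquad\Phi=\Phi_{f,\sigma},\qquad\Theta=1+DV/k.\]
We must show that $\bH(f)=O(D\ell^4\Theta)$. We have $\bH(f)=\Phi(I^-\mid\emptyset)+\bH(f\mid Y_{I^-})$, and we begin with the second term.

If $|Z_j|\le k\sigma$ for all $j$, then $f$ is within $k^2/M$ of $Y$ on $I^-$. By Fact \ref{fact-lift}, any two progressions with this property differ on $I^-$ by a real polynomial of degree at most $D$ with values of size at most $2k^2/M$. Fix one such progression. The itinerary of any other is determined by the position of the difference polynomial relative to $O(k^3)$ hyperplanes in $\R^{D+1}$. This leaves $k^{O(D)}$ possibilities. The event that some $|Z_j|$ exceeds $k\sigma$ has probability at most $2ke^{-k^2/2}$, and $\bH(f)\le k\log M$, so this event contributes $O(1)$. Hence $\bH(f\mid Y_{I^-})=O(D\ell)$.

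To bound $\Phi(I^-\mid\emptyset)$, we build a union of classes $J$, starting from $J=\emptyset$. The \emph{cost} of adding a new class $C$ to $J$ is $\Phi(C\mid J)$. By the chain rule, the costs add up to the final value of $\Phi(J\mid\emptyset)$. For any $j\in C$ we claim that
\begin{equation}\label{eq-cost}
\Phi(C\mid J)\le\Psi_{D,\sigma}(j\mid J)+O(\ell).
\end{equation}
Indeed, with $\xi=[f_j]_{1/M}$ we have $\Phi(C\mid J)\le\bH(\xi\mid Y_J)+\bI(f;Y_C\mid\xi,Y_J)$. The first term is at most $\Psi_{D,\sigma}(j\mid J)+\log k+O(1)$ by Lemma \ref{lem-basic}. By compatibility, $\xi$ determines every $f_i$ with $i\in C$ to within $2\sigma/k$. So the second term is $O(1)$ by the Gaussian channel bound.

Let $T\ge0$ be minimal with $2^T\ge D$, so that $T+1\le\ell$. Put $u=\lfloor k/(30D\ell^2)\rfloor\ge1$. For $-1\le t\le T$, let $I_t$ be obtained by extending $I^-$ by $3Du(t+1)$ elements at each end. Since $3Du\ell\le k/(10\ell)\le\lfloor k/(8\ell)\rfloor$, we have $I_t\su I$. For $0\le t\le T$, put
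\[\Psi_t=\Psi_{D+2^t-1,\ k^{2^t-1}\sigma}.\]
These degrees are at most $3D$, and these noise levels are at most $k^{-10D}$. By Lemma \ref{lem-basic}(ii), we always have $\Psi_t(j\mid J)=O(D\ell)$. For $t=T,T-1,\dots,0$ in turn, we will enlarge $J$ so that
\begin{equation}\label{eq-invariant}
\sum_{j\in I_t}\Psi_t(j\mid J)=O(2^t\ell k\Theta),
\end{equation}
with an implied constant independent of $t$. By Lemma \ref{lem-sample} and $1/u=O(D\ell^2/k)$, this implies
\begin{equation}\label{eq-budget}
\Psi_t(I_{t-1}\mid J)=O(2^tD\ell^3\Theta).
\end{equation}

For $t=T$, the bound (\ref{eq-invariant}) holds with $J=\emptyset$. Suppose that it has been achieved for $t+1$, and put $E=2^t$. Call $j\in I_t$ \emph{heavy} for the current set $J$ if $\Psi_t(j\mid J)\ge K_3E\ell$, where $K_3$ is a large absolute constant. As long as some class contains at least $E$ heavy points, add such a class to $J$. This process stops, because points of $J$ are not heavy. At the end there are at most $EV$ heavy points, so
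\[\sum_{j\in I_t}\Psi_t(j\mid J)\le k\cdot K_3E\ell+EV\cdot O(D\ell).\]
This is (\ref{eq-invariant}) for $t$, and its constant does not depend on the previous rounds.

Let us bound the cost of this round. Suppose that a class $C$ with heavy points $j_1,\dots,j_E$ is added to $J$, and let $h=\min_i\Psi_t(j_i\mid J)\ge K_3E\ell$. By (\ref{eq-cost}) and Lemma \ref{lem-raise} with $F=\emptyset$, the cost of $C$ is at most $h+O(E\ell)\le2h$. On the other hand, by the chain rule and Lemma \ref{lem-raise}, adding $C$ decreases $\Psi_{t+1}(I_t\mid J)$ by at least
\[\sum_{i=1}^E\Psi_{t+1}\big(j_i\mid J\cup\{j_1,\dots,j_{i-1}\}\big)\ge E\big(h-O(E\ell)\big)\ge Eh/2.\]
So the total cost of the round is at most $4/E$ times the value of $\Psi_{t+1}(I_t\mid J)$ at its start. By (\ref{eq-budget}) for $t+1$, this is $O(D\ell^3\Theta)$.

There are at most $\ell$ rounds, so the final set $J$ satisfies $\Phi(J\mid\emptyset)=O(D\ell^4\Theta)$. By Lemma \ref{lem-basic}(i) and (\ref{eq-budget}) for $t=0$, we conclude that
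\[\Phi(I^-\mid\emptyset)\le\Phi(J\mid\emptyset)+\Psi_0(I_{-1}\mid J)=O(D\ell^4\Theta).\qedhere\]
\end{proof}

\end{document}
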